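\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Maj}{\mathrm{MAJ}}
\newcommand{\Mod}{\mathrm{MOD}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Constant-depth circuits with inversion]
{On constant-depth circuits with finite field inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Razborov--Smolensky lower bound, and the natural property behind
it, to constant-depth circuits that may also invert elements of $\F_{2^b}$ and
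test binary polynomials for coprimality. This breaks two of the candidate
pseudorandom functions of Miles and Viola: the function
$\langle (x+\kappa)^{-1},\kappa'\rangle$ in polynomial time, and their $\TC$
candidate in quasi-polynomial time. It also shows that inversion in $\F_{2^n}$,
and square-freeness and coprimality in $\F_2[t]$, are not hard for $\TC$.
\end{abstract}

\maketitle

\section{Introduction -- three open problems}\label{intro}

This paper answers three questions about the computational strength of
arithmetic in characteristic two. Two of them ask whether a few field inversions
suffice to make a function pseudorandom. The third asks whether inversion, or a
test for square-free polynomials, suffices to count. All three answers are
negative. We begin with the questions and what was known about them, and state
our results in section \ref{new results}.

Throughout, logarithms are to base 2 and $0^{-1}=0$, so that
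$x^{-1}=x^{2^b-2}$ on $\F_{2^b}$ for $b\ge 2$. As usual, $\AC[p]$ is the class
of polynomial-size, constant-depth circuits with NOT gates and unbounded fan-in
AND, OR and $\Mod_p$ gates, and $\TC$ is the corresponding class with majority
gates.

\subsection{A single inversion}
A keyed family of functions $\{0,1\}^n\to\{0,1\}$ is \emph{pseudorandom} if no
polynomial-time algorithm with query access can distinguish a random member of
the family from a uniformly random function with non-negligible advantage.
Miles and Viola \cite{MV11,MV} proposed several candidates modelled on the block
cipher AES, whose non-linear component is field inversion. The simplest one
identifies $\{0,1\}^n$ with $\F_{2^n}$ and sets
\begin{equation}\label{F4}
 \mathcal F_4(x)=\langle (x+\kappa)^{-1},\kappa'\rangle ,
\end{equation}
where $\kappa,\kappa'$ form the key and the brackets denote the inner product
modulo 2.

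\begin{question}\label{q one}
Is $\mathcal F_4$ pseudorandom?
\end{question}

As evidence, Miles and Viola proved that it has small bias against linear tests
of weight up to $2^{0.9n}$. In the other direction, Nawaz, Gong and Gupta
\cite{NGG} had shown that a coordinate of $x^{-1}$, or its complement, is
annihilated by a non-zero polynomial of degree $O(\sqrt n)$. Linear algebra
detects this in time $2^{n^{1/2+o(1)}}$. We know of no earlier attack with a
smaller exponent.

\subsection{A bounded number of rounds}
By an \emph{$r$-round inversion network} we mean a composition
$$A_r\circ I_r\circ A_{r-1}\circ\dots\circ A_1\circ I_1\circ A_0 .$$
Here the $A_i$ are $\F_2$-affine maps, which may depend on a key and may change
the length of the state. Each $I_i$ cuts the state into blocks and inverts every
block as an element of a binary field.

The candidate $\mathcal F_3$ of \cite{MV} is such a network, with a constant
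number of rounds and one output bit. It has $\TC$ circuits of size $n^{1+\eps}$.
This size matters because of the theorem of Allender and Kouck\'y \cite{AK} that
lower bounds of size $n^{1+\eps}$ for certain problems would separate $\TC$ from
$\mathsf{NC}^1$. Exponential security, which is the level proposed in
\cite{MV11}, would put such bounds beyond the reach of the natural proofs of
Razborov and Rudich \cite{RR}.

\begin{question}\label{q rounds}
Does $\mathcal F_3$, or any inversion network of polynomial size with a constant
number of rounds, have exponential security? Does one at least resist attacks
running in time $2^{n^c}$, for some $c>0$?
\end{question}

\subsection{Square-free polynomials and majority}
Razborov \cite{Razborov} and Smolensky \cite{Smolensky} proved that the majority
function $\Maj$ is not in $\AC[p]$ for any prime $p$. A standard way to place
another problem outside these classes is to reduce majority to it, that is, to
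prove it hard for $\TC$. Allender, Saks and Shparlinski \cite{ASS} did so for
the square-free integers, and also for primality and for the greatest common
divisor.

Less is known for polynomials. Allender, Bernasconi, Damm, von zur Gathen, Saks
and Shparlinski \cite{ABDGSS} proved that square-freeness and coprimality in
$\F_2[t]$ are not in $\AC[p]$ for odd $p$, which leaves out the case $p=2$. In
$\F_{2^n}$, iterated multiplication and exponentiation are outside $\AC[2]$ by
work of Healy and Viola \cite{HV}, and so are cube roots and cubic residuosity
by work of Kopparty \cite{Kopparty}. These lower bounds do not cover inversion.
To our knowledge the following has remained open.

\begin{question}\label{q hard}
Is there a constant-depth reduction, possibly using parity gates, from majority
to square-freeness in $\F_2[t]$, to coprimality in $\F_2[t]$, or to inversion in
$\F_{2^n}$?
\end{question}

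\section{Circuits with arithmetic gates}

\subsection{The model and the defect}
One model covers all three questions. A \emph{circuit} is a sequence of gates of
the following kinds.
\begin{itemize}
\item An \emph{OR gate}, with any number of input bits.
\item An \emph{inversion gate}, with $b$ input bits and $b$ output bits for any
$b$. It computes $x\mapsto x^{-1}$ in some basis of $\F_{2^b}$ over $\F_2$.
\item A \emph{coprimality gate}, with input bits
$f_0,\dots,f_{d-1},g_0,\dots,g_m$ for any $d\ge1$ and $m\ge0$. It outputs 1 if
and only if
$$f=t^d+\sum_{i<d}f_it^i\qquad\text{and}\qquad g=\sum_{i\le m}g_it^i$$
are coprime in $\F_2[t]$.
\end{itemize}
Every input bit of a gate is an arbitrary $\F_2$-affine function of the
variables and of the output bits of earlier gates. The output of the circuit is
another such affine function. Thus NOT and parity gates are free, and AND gates
are available through De Morgan's law.

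The \emph{size} of a circuit is the total number of input bits of its gates. Its
\emph{depth} is the largest number of gates on a directed path, with each
coprimality gate counted twice. An output bit of an $r$-round inversion network
has depth at most $r$, and size at most the sum of the lengths of the states.

We measure functions by the rank of a multiplication map. Let
$$K=\overline{\F}_2,\qquad \Omega=\{0,1\}^k,\qquad N=2^k,$$
and let $R$ be the algebra of all functions $\Omega\to K$. Let $V_j\subseteq R$
be the space of multilinear polynomials of degree at most $j$ in the coordinates
$\omega_1,\dots,\omega_k$. For $\phi\in R$ and integers $j,s\ge0$, define
\begin{align*}
 \rho_{j,s}(\phi)&=\rank\bigl(V_j\to R/V_{j+s},\ v\mapsto\phi v\bigr),\\
 \delta_s(\phi)&=\frac1N\max_{j\ge0}\rho_{j,s}(\phi).
\end{align*}
We call $\delta_s(\phi)$ the \emph{defect} of $\phi$ at degree $s$. It is small
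when multiplication by $\phi$ raises degrees by at most $s$ on a subspace of
small codimension in each $V_j$.

Ranks of this kind are not new. They underlie Smolensky's argument
\cite{Smolensky,Smolensky93}, and Razborov and Rudich \cite{RR} used the
dimension of $V_{k/2}+\phi V_{k/2}$ to show that his proof is natural. The
kernel of the map consists of the relations used in the fast algebraic attacks
of Courtois \cite{Courtois}.

\subsection{New results}\label{new results}
Our main theorem says that shallow circuits have small defect at
polylogarithmic degree.

\begin{thm}\label{main thm}
Let $D\ge1$, $S\ge2$ and $0<\eta\le1$. Suppose that $\phi:\Omega\to\F_2$ is
computed by a circuit of depth at most $D$ and size at most $S$. Then
$$\delta_s(\phi)\le\eta\qquad\text{for}\qquad
 s=3^{D^2}\bigl\lceil\log(2S^3/\eta)\bigr\rceil^{D}.$$
\end{thm}

A random function has large defect, and the defect can be computed by linear
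algebra. This gives an attack on every function in the model at once.

\begin{thm}\label{test thm}
There is an absolute constant $C$ with the following property. Let $D\ge1$ and
$S\ge n\ge2$, put $k_0=C^{D^2}(\log S)^{2D-1}$, and suppose $n\ge k_0$. There is
a deterministic algorithm, making non-adaptive queries to a function
$\{0,1\}^n\to\{0,1\}$ and running in time $2^{O(k_0)}$, which
\begin{enumerate}
\item accepts every function computed by a circuit of depth at most $D$ and size
at most $S$;
\item accepts a uniformly random function with probability at most $\exp(-S)$.
\end{enumerate}
\end{thm}

Taking $D=r$ and $S=n^{O(1)}$ answers Question \ref{q rounds}.

\begin{cor}
For fixed $r$, any family of $r$-round inversion networks with states of
polynomial length can be distinguished from random functions, with advantage
$1-o(1)$, in time $2^{O((\log n)^{2r-1})}$. In particular $\mathcal F_3$ is
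broken in quasi-polynomial time. If $r=o(\sqrt{\log n})$, the time is
$2^{n^{o(1)}}$.
\end{cor}

For one round the attack takes polynomial time, which already answers Question
\ref{q one}. In that case we can give modest exponents.

\begin{thm}\label{F4 thm}
For all sufficiently large $n$ there is a deterministic algorithm, making
$O(n^{3.11})$ non-adaptive queries and $O(n^7)$ bit operations, which accepts
the function \eqref{F4} for every key, and accepts a uniformly random function
with probability at most $\exp(-n)$.
\end{thm}

Majority has large defect too, so the Razborov--Smolensky bound survives the
addition of the new gates.

\begin{thm}\label{maj thm}
Fix $D\ge1$ and let $k$ be odd. A circuit of depth $D$ and size $S\ge2$ agrees
with majority on at most a proportion
$$\frac12+O_D\left(\frac{(\log kS)^D}{\sqrt k}\right)$$
of $\{0,1\}^k$. In particular, a circuit of depth $D$ computing majority on $k$
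bits has size $\exp(\Omega(k^{1/2D}))$. The same size bound holds for $\Mod_q$,
for every fixed odd $q\ge3$.
\end{thm}

This answers Question \ref{q hard}.

\begin{cor}\label{hard cor}
Majority has no $\AC[2]$ circuits with oracle gates for square-freeness in
$\F_2[t]$, coprimality in $\F_2[t]$ and inversion in binary fields, even when
all three are allowed together. In particular none of these problems is hard for
$\TC$ under constant-depth reductions.
\end{cor}

To deduce the corollary, we express the oracles by our gates. Two arbitrary
polynomials $f,g\in\F_2[t]$ of degree at most $m$ are coprime exactly when
$f=1$, or $(f,g)=(0,1)$, or $f$ has some degree $d$ with $1\le d\le m$ and the
corresponding coprimality gate accepts. This is a circuit of constant depth and
polynomial size. Moreover $f$ is square-free if and only if it is coprime to its
derivative, whose coefficients are linear in those of $f$.

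The classical proof of the lower bound replaces each gate by a polynomial of low
degree that is correct on most inputs. No such approximation is known for
inversion, and we do not construct one. We use instead the fact that squaring
does not increase the degree in characteristic two, which is also basic to
\cite{HV,Kopparty,NGG}. It implies that the first $L$ Taylor coefficients of
$1/(1-z\phi)$ at $z=0$ cost only a factor $\log L$ in degree. The inverse of
$\phi$ is a coefficient of the same rational function at $z=\infty$. The new
step, Proposition \ref{extrapolation}, passes from one expansion to the other at
the price of $O(1/L)$ in the defect.

\section{Proof of main theorem}

We first split each coprimality gate in two. Given its input $f,g$, let
$A=\F_2[t]/(f)$. By the Chinese Remainder Theorem $A=A_0\times A_1$, where $g$
is nilpotent in $A_0$ and invertible in $A_1$. Let $\pi=(1,0)\in A$. Then $f$
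and $g$ are coprime if and only if $\pi=0$.

For $h\in\F_2[t]$, let $\tau(h)$ be the coefficient of $t^{-1}$ in the expansion
of $h/f$ in $\F_2((t^{-1}))$. It depends only on the class of $h$ in $A$. If
$h\ne0$ has degree $c<d$, then $\tau(t^{d-1-c}h)=1$. Hence $\pi=0$ if and only
if the $d$ bits
\begin{equation}\label{residue bits}
 \tau(t^i\pi),\qquad 0\le i<d,
\end{equation}
all vanish. We call the gate with inputs $f,g$ and outputs \eqref{residue bits}
a \emph{residue gate}. A coprimality gate is thus a residue gate followed by a
negated OR gate, which is why it counts twice towards the depth.

The theorem will follow from a bound for a single gate.

\begin{prop}\label{gate prop}
Let $\ell\ge4$ be an integer and suppose $L=2^\ell\ge S\ge2$. Consider an OR,
inversion or residue gate with at most $S$ inputs. Suppose that each input is a
function $\Omega\to\F_2$ with $\delta_s\le\eps$. Then each output $\psi$
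satisfies
$$\delta_{3\ell s}(\psi)\le L^6\eps+S^2/L.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main thm}]
Split the coprimality gates as above. By a \emph{wire} we mean an input bit of a
gate, or the output of the circuit. Each wire is the sum of an affine function
of the variables and at most $S$ gate outputs. Its \emph{level} is the largest
number of gates on a path leading to it.

Put $\lambda=\lceil\log(2S^3/\eta)\rceil\ge4$, and for $0\le i\le D$ let
$$\ell_i=9^{D-i}\lambda,\qquad L_i=2^{\ell_i},\qquad
 s_i=\prod_{1\le u\le i}3\ell_u .$$
We claim that every wire of level at most $i$ has $\delta_{s_i}\le2S^3/L_i$.
Wires of level 0 are affine, so they have $\delta_1=0$. For $i\ge1$, the gates
that feed a wire of level at most $i$ have inputs of level at most $i-1$. Apply
Proposition \ref{gate prop} to these gates with $\ell=\ell_i$. Since rank is
subadditive, $S\le L_i$ and $L_{i-1}=L_i^9$, the wire has
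$$\delta_{s_i}\le S\left(L_i^6\cdot\frac{2S^3}{L_i^9}+\frac{S^2}{L_i}\right)
 \le\frac{2S^3}{L_i^2}+\frac{S^3}{L_i}\le\frac{2S^3}{L_i}.$$
This proves the claim. Finally $2S^3/L_D\le\eta$ and
$s_D=3^D9^{D(D-1)/2}\lambda^D=3^{D^2}\lambda^D$.
\end{proof}

The rest of this section proves Proposition \ref{gate prop}.

\subsection{Elementary bounds on the defect}

\begin{lem}\label{basic lem}
Let $\phi,\psi\in R$ and $a,b\in K$. The defect $\delta_s(\phi)$ is
non-increasing in $s$, and vanishes if $\phi\in V_s$. Moreover
\begin{align}
 \label{sum}\delta_s(a\phi+b\psi)&\le\delta_s(\phi)+\delta_s(\psi),\\
 \label{product}\delta_{s+s'}(\phi\psi)&\le\delta_s(\phi)+\delta_{s'}(\psi),\\
 \label{square}\delta_s(\phi^2)&=\delta_s(\phi).
\end{align}
\end{lem}

\begin{proof}
The first assertions follow from $V_{j+s}\subseteq V_{j+s+1}$ and
$V_sV_j\subseteq V_{j+s}$, and \eqref{sum} is the subadditivity of rank.

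For \eqref{product}, the space $U=\{v\in V_j:\phi v\in V_{j+s}\}$ has
codimension $\rho_{j,s}(\phi)$ in $V_j$. Within $U$, the condition
$\psi\phi v\in V_{j+s+s'}$ has codimension at most $\rho_{j+s,s'}(\psi)$.

For \eqref{square}, the map $\sigma(v)=v^2$ is a ring automorphism of $R$ which
is semilinear over $K$, so it preserves the dimensions of subspaces. It fixes
every monomial, since $\omega_i^2=\omega_i$, so $\sigma(V_j)=V_j$ for all $j$.
It therefore maps $U$ onto $\{v\in V_j:\phi^2v\in V_{j+s}\}$.
\end{proof}

If $0\le a<2^\ell$, then $\phi^a$ is a product of at most $\ell$ functions of
the form $\phi^{2^i}$. Hence \eqref{product} and \eqref{square} give
\begin{equation}\label{powers}
 \delta_{\ell s}(\phi^a)\le\ell\,\delta_s(\phi)\qquad(0\le a<2^\ell).
\end{equation}

\subsection{Bounding the coefficients at infinity}
The next proposition rests on the familiar comparison between the degree of a
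determinant and its order of vanishing.

\begin{prop}\label{extrapolation}
Let $d,h\ge0$ be integers. For each $\omega\in\Omega$ let
$\Phi_\omega=P_\omega/Q_\omega$, where $P_\omega,Q_\omega\in K[z]$ have degree
at most $d$ and $Q_\omega(0)\ne0$. Suppose that every $\Phi_\omega$ has a pole
of order at most $h$ at infinity, as is always the case for $h=d$. Define
$\phi_a,\psi_u\in R$ by the expansions
$$\Phi_\omega(z)=\sum_{a\ge0}\phi_a(\omega)z^a\ \text{ at }0,\qquad
 \Phi_\omega(z)=\sum_{u\ge0}\psi_u(\omega)z^{h-u}\ \text{ at }\infty .$$
Then for all integers $s,u\ge0$ and $L\ge1$,
$$\delta_s(\psi_u)\le\sum_{a<L}\delta_s(\phi_a)+\frac{(u+1)d}{L}.$$
\end{prop}

\begin{proof}
Fix $j$, put $W=R/V_{j+s}$, and let
$$U=\{v\in V_j:\phi_av\in V_{j+s}\text{ for all }a<L\}.$$
The codimension of $U$ in $V_j$ is at most $N\sum_{a<L}\delta_s(\phi_a)$. It is
therefore enough to show that multiplication by $\psi_u$, as a map $U\to W$, has
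rank at most $(u+1)dN/L$.

Choose bases of $U$ and $W$, and use the indicator functions of points as a
basis of $R$. Let $B$ and $B'$ be the matrices of the projection $R\to W$ and of
the inclusion $U\to R$. They have entries in $K$. Consider
$$M(z)=B\cdot\operatorname{diag}\bigl(\Phi_\omega(z)\bigr)_{\omega\in\Omega}
 \cdot B',$$
and let $\nu$ be its rank over $K(z)$. The coefficient of $z^a$ in its expansion
at 0 is the matrix of multiplication by $\phi_a$ from $U$ to $W$. By the choice
of $U$, every entry of $M(z)$ vanishes to order at least $L$ at 0.

Suppose $\nu>0$, and let $\Delta(z)$ be a non-zero $\nu\times\nu$ minor of
$M(z)$. It vanishes to order at least $\nu L$ at 0. By the Cauchy--Binet
formula,
$$\Delta=\sum_{T\subseteq\Omega,\ |T|=\nu}c_T\prod_{\omega\in T}\Phi_\omega$$
for some $c_T\in K$. Hence $\Delta\prod_{\omega\in\Omega}Q_\omega$ is a non-zero
polynomial of degree at most $dN$ which is divisible by $z^{\nu L}$. So, whether
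or not $\nu=0$,
\begin{equation}\label{generic rank}
 \nu\le dN/L.
\end{equation}

Now put $w=1/z$ and expand at infinity:
$$w^hM(1/w)=\sum_{u\ge0}M_uw^u,$$
where $M_u$ is the matrix of multiplication by $\psi_u$ from $U$ to $W$. The
left side is a matrix of rank $\nu$ over the principal ideal domain $K[[w]]$, so
its image is generated by $\nu$ elements. The reduction of this image modulo
$w^{u+1}$ thus has dimension at most $(u+1)\nu$ over $K$. For every $v\in U$,
the reduction contains $\sum_{i\le u}(M_iv)w^i$. Taking the coefficient of $w^u$
shows that $\rank M_u\le(u+1)\nu$, and \eqref{generic rank} completes the proof.
\end{proof}

\subsection{Bounding the defect: OR and inversion gates}
Write $[\phi=0]$ for the indicator function of the zero set of $\phi$.

\begin{lem}\label{inverse lem}
Let $\phi\in R$, $\ell\ge1$ and $L=2^\ell$. Both $\delta_{\ell s}(\phi^{-1})$
and $\delta_{\ell s}([\phi=0])$ are at most
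$$\ell L\,\delta_s(\phi)+2/L.$$
\end{lem}

\begin{proof}
Apply Proposition \ref{extrapolation} to $\Phi_\omega=1/(1-z\phi(\omega))$, with
$d=1$ and $h=0$. The coefficients at 0 are $\phi_a=\phi^a$, and are bounded by
\eqref{powers}. If $\phi(\omega)=0$ then $\Phi_\omega=1$. Otherwise
$\Phi_\omega=\phi(\omega)^{-1}z^{-1}+O(z^{-2})$ at infinity, as the
characteristic is two. Thus $\psi_0=[\phi=0]$ and $\psi_1=\phi^{-1}$.
\end{proof}

Consider an OR gate or an inversion gate as in Proposition \ref{gate prop}, with
inputs $\xi_1,\dots,\xi_b$, where $b\le S\le L$. Let $\beta_1,\dots,\beta_b$ be
a basis of $\F_{2^b}\subset K$ over $\F_2$. For an inversion gate, take the
basis that defines the gate. The function $\phi=\sum_i\beta_i\xi_i$ has
$\delta_s(\phi)\le b\eps$.

The output of the OR gate is $1+[\phi=0]$. Every $\F_2$-linear form on
$\F_{2^b}$ is given by the trace, so each output of the inversion gate is
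\begin{equation}\label{trace}
 \Tr(\gamma\phi^{-1})=\sum_{i<b}(\gamma\phi^{-1})^{2^i}
\end{equation}
for some $\gamma\in\F_{2^b}$. In both cases, Lemmas \ref{basic lem} and
\ref{inverse lem} show that the output $\psi$ has
$$\delta_{3\ell s}(\psi)\le\delta_{\ell s}(\psi)
 \le b\left(\ell Lb\eps+\frac2L\right)\le L^4\eps+\frac{S^2}{L}.$$
This proves Proposition \ref{gate prop} for these two kinds of gate.

\subsection{Bounding the defect: Residue gates}
Here the modulus $f$ varies with $\omega$, and so do $g$, $A$, $\tau$ and $\pi$.
We suppress this dependence in the notation. We have $d+m+1\le S\le L$.

Fix $0\le i<d$. Extend $\tau$ linearly to $A\otimes\F_2(z)$, and put
$$\Phi_\omega(z)=\tau\left(\frac{t^i}{1-zg}\right).$$
Let $G$ be the $d\times d$ matrix of multiplication by $g$ on $A$. By Cramer's
rule, $\Phi_\omega$ is a polynomial of degree less than $d$ divided by
$\det(1-zG)$. This denominator has degree at most $d$ and equals 1 at $z=0$. So
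Proposition \ref{extrapolation} applies with $h=d$.

At infinity, $(1-zg)^{-1}$ expands as the polynomial $\sum_{a<d}z^ag^a$ on
$A_0$, and as $\sum_{a\ge1}z^{-a}g^{-a}$ on $A_1$. Its constant term is $\pi$.
The output bit we wish to bound is therefore
$$\psi_d=\tau(t^i\pi).$$

The coefficients at 0 are $\phi_a=\tau(t^ig^a)$. To bound their defects we
remove the division by $f$ from the definition of $\tau$. Let $a<L$, put
$E=L^2$, and let
$$P(t)=t^ig(t)^af(t)^{E-1}.$$
Since $i<d$ and $ma<E$, we have
\begin{equation}\label{deg P}
 \deg P\le(d-1)+(E-1)+d(E-1)=(d+1)E-2<L^3 .
\end{equation}
As $E$ is a power of two, $f^E=t^{dE}+\sum_{c<d}f_ct^{cE}$. Hence
$$\frac{t^ig^a}{f}=\frac{P}{f^E}=Pt^{-dE}\bigl(1+O(t^{-E})\bigr)
 =Pt^{-dE}+O(t^{-2}),$$
where the last step uses \eqref{deg P}. So $\phi_a$ is the coefficient of
$t^{dE-1}$ in $P$.

By \eqref{deg P} and Lagrange interpolation, this coefficient is a linear
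combination of the values $P(\theta)$ at $L^3$ fixed points $\theta\in K$, with
weights independent of $\omega$. Each of $f(\theta)$ and $g(\theta)$ is a
constant plus a linear combination of at most $L$ inputs of the gate, so it has
$\delta_s\le L\eps$. We have $a<2^\ell$ and $E-1<2^{2\ell}$, so \eqref{powers}
and \eqref{product} give $\delta_{3\ell s}(P(\theta))\le3\ell L\eps$. Since
$3\ell\le L$ for $\ell\ge4$, it follows that
$$\delta_{3\ell s}(\phi_a)\le3\ell L^4\eps\le L^5\eps\qquad(a<L).$$
Proposition \ref{extrapolation} now yields
$$\delta_{3\ell s}(\psi_d)\le L^6\eps+\frac{(d+1)d}{L}
 \le L^6\eps+\frac{S^2}{L}.$$
This finishes the proof of Proposition \ref{gate prop}, and with it that of
Theorem \ref{main thm}. \qed

\section{Proof of Theorems \ref{test thm}, \ref{F4 thm}, \ref{maj thm}}

\subsection{The rank test}
We start with an observation of Smolensky \cite{Smolensky}. Let
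$\zeta\in K\setminus\{0,1\}$ and $\chi(\omega)=\zeta^{|\omega|}$, where
$|\omega|$ is the Hamming weight. Then
\begin{equation}\label{smolensky}
 R=V_{k-1-j}\oplus\chi V_j\qquad(0\le j<k).
\end{equation}
Indeed, the functions $y_i=1+(\zeta-1)\omega_i$ and their inverses lie in $V_1$,
and the products $y_I=\prod_{i\in I}y_i$ span $R$. If $|I|\le k-1-j$ then
$y_I\in V_{k-1-j}$. Otherwise $y_I=\chi\prod_{i\notin I}y_i^{-1}\in\chi V_j$.
The sum is direct because the two dimensions add up to $N$.

\begin{lem}\label{random lem}
Let $k=2j+s+1$ and $v=\dim V_j$. If $\phi:\Omega\to\F_2$ is uniformly random,
then
$$\Pr\bigl(\rho_{j,s}(\phi)\le v/8\bigr)\le\exp\left(-\frac{v^2}{32N}\right).$$
\end{lem}

\begin{proof}
Take $\zeta\in\F_4\setminus\F_2$. By \eqref{smolensky}, $\rho_{j,s}(\chi)=v$.
Write $\chi=\chi_0+\zeta\chi_1$ with $\chi_0,\chi_1$ taking values in $\F_2$.
One of these, say $\chi_*$, has $\rho_{j,s}(\chi_*)\ge v/2$. We now pair $\phi$
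with $\phi+\chi_*$, as in \cite{RR}. The two have the same distribution, and
their ranks add up to at least $v/2$. So $\rho_{j,s}(\phi)$ has expectation at
least $v/4$.

Changing one value of $\phi$ changes the rank by at most 1. McDiarmid's
inequality \cite{McDiarmid} says that a function of $N$ independent variables
with this property falls below its mean by $x$ or more with probability at most
$\exp(-2x^2/N)$. Take $x=v/8$.
\end{proof}

Given $j,s$ with $k=2j+s+1\le n$, the \emph{rank test} on a function of $n$ bits
runs as follows.
\begin{enumerate}
\item Query the $N=2^k$ points whose last $n-k$ coordinates vanish. Call the
resulting function $\phi:\Omega\to\F_2$.
\item Form the $v\times v$ matrix whose rows are indexed by the monomials of
degree greater than $j+s$, and whose columns are indexed by the monomials $\mu$
of degree at most $j$. The column of $\mu$ lists the corresponding coefficients
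of the multilinear polynomial representing $\phi\mu$.
\item Accept if the rank of this matrix is at most $v/8$.
\end{enumerate}
The matrix has entries in $\F_2$, and its rank is $\rho_{j,s}(\phi)$. Each
column takes $O(kN)$ bit operations by the fast M\"obius transform, so the test
takes $O(nN+kNv+v^3)$ bit operations in all.

To estimate $v$ we use the standard inequalities
\begin{equation}\label{entropy}
 \frac{2^{kH(j/k)}}{k+1}\le\binom kj\le v\le2^{kH(j/k)}\quad(j\le k/2),
 \qquad H(x)\ge4x(1-x),
\end{equation}
where $H$ is the binary entropy function.

\subsection{Proof of Theorem \ref{test thm}}
Let $\eta=1/(16S^2)$ and take $s$ from Theorem \ref{main thm}. Thus
$s=3^{D^2}\lambda^D$, where $\lambda=\lceil\log(32S^5)\rceil\le11\log S$. Let
$k$ be the least integer with
$$k\ge\frac{(s+1)^2}{\log S},\qquad k\equiv s+1\pmod 2.$$
Then $k\ge s+1$, and $k\le k_0\le n$ if $C$ is large enough. We run the rank
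test with $j=(k-s-1)/2$. It takes time $2^{O(k_0)}$.

By \eqref{entropy} we have $kH(j/k)\ge k-(s+1)^2/k\ge k-\log S$. Since
$k+1\le2S$, this gives
$$v\ge\frac{N}{S(k+1)}\ge\frac{N}{2S^2}=8\eta N .$$
Fixing variables increases neither the size nor the depth of a circuit. So for a
function computed by one of our circuits, Theorem \ref{main thm} gives
$\rho_{j,s}(\phi)\le\eta N\le v/8$, and the test accepts.

For a random function, note that $k\ge(3\lambda)^2/\log S\ge9\lambda$, so
$N\ge128S^5$. Hence $v^2/(32N)\ge N/(128S^4)\ge S$, and Lemma \ref{random lem}
applies. \qed

\subsection{Proof of Theorem \ref{F4 thm}}
Let $j$ be the least positive integer with
$$(5/4)^{5j}\ge32n(5j+1),$$
and run the rank test with $s=3j$ and $k=5j+1$. We have $j=O(\log n)$, so
$k\le n$ for large $n$. By minimality, $(5/4)^{5j}=O(n\log n)$. As
$1/\log(5/4)<3.107$, the number of queries is
$$N=2^{5j+1}=O(n^{3.11}).$$
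Since $H(1/5)<0.73$, we have $v\le N^{0.73}$, and the test takes $O(n^7)$ bit
operations. In the other direction, \eqref{entropy} gives
\begin{equation}\label{v lower}
 v\ge\binom{5j}{j}\ge\frac{4^j(5/4)^{5j}}{5j+1}\ge32n\cdot4^j .
\end{equation}

On the queried points, $x+\kappa$ is an affine function of $\omega$ with
coefficients in $\F_{2^n}\subset K$, so $\delta_1(x+\kappa)=0$. Lemma
\ref{inverse lem} with $\ell=3j$ gives
$\delta_{3j}((x+\kappa)^{-1})\le2^{1-3j}$. As in \eqref{trace}, the restriction
$\phi$ of $\mathcal F_4$ equals $\sum_{i<n}(\gamma(x+\kappa)^{-1})^{2^i}$ for
some $\gamma\in\F_{2^n}$. By Lemma \ref{basic lem} and \eqref{v lower},
$$\rho_{j,3j}(\phi)\le n\cdot2^{1-3j}N=4n\cdot4^j\le v/8 .$$
So the test accepts $\mathcal F_4$ for every key.

Finally, \eqref{v lower} also shows that $v\ge12^j/(5j+1)$. For large $n$ we
therefore have
$$\frac{v^2}{32N}\ge\frac{32n\cdot4^j\,v}{64\cdot32^j}=\frac{nv}{2\cdot8^j}
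 \ge n,$$
and Lemma \ref{random lem} bounds the probability of accepting a random
function. \qed

\subsection{Proof of Theorem \ref{maj thm}}
Given Theorem \ref{main thm}, this is the argument of
\cite{Smolensky,Smolensky93}. Put $j=(k-1)/2$. Every binomial coefficient
$\binom ki$ is at most $N/\sqrt k$, so
\begin{equation}\label{codim}
 \dim R/V_{j+s}\ge N\left(\frac12-\frac{s}{\sqrt k}\right).
\end{equation}

Any function on the ball $|\omega|\le j$ is the restriction of an element of
$V_j$, because the evaluation matrix of the monomials is unitriangular. By
symmetry the same is true of the complementary ball $|\omega|\ge j+1$. Thus
$R=V_j+\Maj\cdot V_j$, and $\rho_{j,s}(\Maj)=\dim R/V_{j+s}$.

Suppose that a circuit computes a function $\phi$ which agrees with $\Maj$ on a
proportion $\frac12+\gamma$ of $\Omega$. Multiplication by $\Maj-\phi$ has rank
at most $(\frac12-\gamma)N$. Apply Theorem \ref{main thm} with $\eta=k^{-1/2}$,
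so that $s=O_D((\log kS)^D)$. By \eqref{codim} and the subadditivity of rank,
$$\frac12-\frac{s}{\sqrt k}\le\frac{1}{\sqrt k}+\frac12-\gamma .$$
Hence $\gamma\le(s+1)/\sqrt k$, as claimed. Taking $\gamma=\frac12$ gives the
size bound.

Now suppose that a circuit of depth $D$ and size $S$ computes $\Mod_q$ on $n$
bits. Choose an odd $k$ with $n-q-1\le k\le n-q$. Fixing the other inputs
suitably gives circuits for the indicators of all $q$ residue classes of
$|\omega|$ modulo $q$. As $q$ is odd, $K$ contains a primitive $q$-th root of
unity $\zeta$, and $\chi=\zeta^{|\omega|}$ is a linear combination of these
indicators. Theorem \ref{main thm} with $\eta=1/(4q)$ gives
$\delta_s(\chi)\le\frac14$ for some $s=O_{D,q}((\log S)^D)$. On the other hand
$\rho_{j,s}(\chi)=\dim R/V_{j+s}$ by \eqref{smolensky}. So \eqref{codim} forces
$s\ge\sqrt k/4$, which is the required bound. \qed

\begin{remark}
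A coprimality gate cannot be replaced by a gate that outputs the greatest common
divisor. Let $f=P_1\cdots P_k$ be a product of distinct irreducible polynomials
of a common degree $O(\log k)$, and let $g=\sum_i\omega_if/P_i$. Then
$\gcd(f,g)=\prod_{\omega_i=0}P_i$, whose degree determines $|\omega|$. So
majority reduces to the greatest common divisor in $\F_2[t]$. By Corollary
\ref{hard cor}, computing it does not reduce in constant depth to deciding
whether it equals 1.
\end{remark}

\begin{remark}
Our attacks distinguish the candidates from random functions, and we make no
claim to recover their keys. They give nothing for networks with logarithmically
many rounds, and have no bearing on the security of AES itself. We also do not
decide whether inversion, coprimality or square-freeness lies in $\AC[2]$. Our
results show that a lower bound for them cannot come from a reduction from
majority or from $\Mod_q$.
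\end{remark}

\end{document}
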